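\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,a4wide,hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\Fam}{\mathfrak{F}}
\newcommand{\Exc}{\mathfrak{E}}
\newcommand{\sm}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fin}{\operatorname{fin}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sprod}[2]{\langle#1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
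\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Delocalization of Hecke eigenfunctions]{On the delocalization of Hecke eigenfunctions on quaternion algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Hecke eigenvector of the supersingular isogeny graphs on $n$ vertices.
By the sup-norm bound of Khayutin--Nelson--Steiner, a set of $n^{1/2-\eta}$ vertices carries a negligible part of its mass.
We replace the exponent $1/2$ by the optimal exponent $1$.
The result extends to quaternion algebras over number fields that ramify at a finite prime, uniformly in the discriminant, the level and the archimedean type.
It follows from an expansion estimate for small sets that goes beyond the Ramanujan bound.
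\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
How small a set of vertices can carry an eigenvector of a large regular graph?
Brooks and Lindenstrauss \cite{BrL} considered graphs of fixed degree with $n$ vertices and girth $\gg\log n$.
They showed that a set carrying a fixed proportion of the $\ell^2$-mass has at least $n^c$ elements for some $c>0$ (see also \cite{GS}).
A large spectral gap does not force $c$ to be close to $1$.
Localized eigenvectors occur on near-Ramanujan graphs of high girth \cite{AGS}, and Kamber and Kaufman \cite{KK} found Ramanujan graphs with eigenvectors supported on $O(\sqrt n)$ vertices.
There is a similar barrier for expansion.
In a $k$-regular Ramanujan graph, small sets expand by a factor of about $k/2$ \cite{Ka}, and in general the ideal factor $k$ is not attained \cite{KK}.

The Ramanujan graphs attached to quaternion algebras over $\mathbb{Q}$ come in commuting families, and for these one expects much more.
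The basic example is the set $V$ of isomorphism classes of supersingular elliptic curves in characteristic $N$.
It has $n=N/12+O(1)$ elements.
For each prime $p\ne N$ the $p$-isogeny graph on $V$ has the adjacency operator
\[
M_pf(x)=\sum_{C\subset x,\ \#C=p}f(x/C).
\]
A \emph{Hecke eigenvector} is a common eigenvector of the $M_p$.
Such vectors are expected to be spread over essentially all of $V$.
The question has been studied in connection with central $L$-values \cite{MW} and with the quantum sampling of supersingular curves \cite{MDJ}.

For an individual eigenvector $\varphi$, the best available information comes from the sup-norm problem.
Normalize $\varphi$ to have mean square one.
Blomer and Michel \cite{BM1,BM2} proved $\norm{\varphi}_\infty\ll n^{1/3+\epsilon}$, and Khayutin, Nelson and Steiner \cite{KNS} lowered the exponent to $1/4$.
This excludes concentration on $n^{1/2-\eta}$ vertices.
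It leaves open whether $\varphi$ can vanish outside a set of $n^{0.51}$ vertices.

\subsection{}
In this paper we obtain the optimal exponent.
For $E\subset V$ let $\abs{E}$ be the number of curves in $E$, each counted with the weight $2/\#\operatorname{Aut}(x)$.
(This weight is $1$ with at most two exceptions.)
Let $\mathcal N_p(E)$ be the set of neighbors of $E$ in the $p$-isogeny graph.

\begin{theorem} \label{thm: intro}
Let $0<\eta\le1$ and $0<\epsilon\le\eta/80$.
There exists $\delta>0$ such that the following holds for all sufficiently large primes $N$ and all $E\subset V$ with $\abs E\le n^{1-\eta}$.
\begin{enumerate}
\item Every Hecke eigenvector $\varphi$ satisfies
\[
\sum_{x\in E}\abs{\varphi(x)}^2\le n^{-\delta}\sum_{x\in V}\abs{\varphi(x)}^2.
\]
\item For all but a proportion $n^{-\delta}$ of the primes $N^\epsilon<p\le2N^\epsilon$ we have
\[
\abs{\mathcal N_p(E)}\ge(1-n^{-\delta})(p+1)\abs E.
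\]
\end{enumerate}
In particular, every Hecke eigenvector has $n^{1-o(1)}$ non-zero entries.
\end{theorem}

The exceptional primes in the second part may depend on $E$.
The general statements are Theorems \ref{thm: operator} and \ref{thm: mass}.
They concern any quaternion algebra over a number field that ramifies at a finite prime, and any level prime to the discriminant.
Thus they also cover Hecke eigenfunctions on the sphere, holomorphic and Maass forms on Shimura curves, and forms on arithmetic hyperbolic $3$-manifolds attached to such algebras.
For all of these, the $L^1$-norm and the $L^2$-norm agree up to an arbitrarily small power of the discriminant, level, weight and eigenvalue (Corollary \ref{cor: norms}).

We describe the proof.
Let $\Theta$ be an average of normalized Hecke operators over the primes of size $X=n^\epsilon$.
If $\varphi$ concentrates on a small set, then there is a non-negative function $g$, concentrated on a small set, for which $\Theta g$ is almost as large as $g$.
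The large sieve shows that only $n^{o(1)}$ automorphic representations can be responsible for this.
We cannot prove that these exceptional representations do not exist.
However, their number remains $n^{o(1)}$ if we admit all auxiliary levels $pq$ with $p,q$ of size $X$.
For most pairs $(p,q)$, therefore, \emph{every exceptional form of auxiliary level $pq$ is old}.
We apply this to the geometric mean of $g$ and a Hecke translate of $g$.
The outcome is a new eigenfunction of the original level, which is more concentrated than $\varphi$ by a fixed power of $X$.
After boundedly many repetitions this contradicts the trivial sup-norm bound.

Several ingredients are familiar.
The relation between the Hecke operators at $p$ and $p^2$ is used as in \cite{IS}.
Hecke operators at many primes were used to bound the mass of small tubes in \cite{BoL}, and together with positivity to bound a sparse part of the spectrum in \cite{FL}.
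The count of exceptional representations is Linnik's argument as adapted by Duke and Kowalski \cite{DK}, with the large sieve of Thorner and Zaman \cite{TZ} as input.
The passage to ever finer scales is reminiscent of Walsh's work on Fourier uniformity \cite{Wa}.

\subsection{}
One can also approach delocalization through $L$-functions.
A fixed zero-free half-plane for the standard and adjoint $L$-functions of $\GL_2$ would remove the exceptional representations.
Alternatively, sharp $L^4$-bounds would imply the first part of Theorem \ref{thm: intro}.
These are tied to moments of triple product $L$-functions.
In the level aspect they are known on average \cite{Bl,KNS}, which gives no comparable information on a prescribed form.
Sharp individual bounds have been obtained from Fourier expansions, for Maass forms on the modular surface by Ki \cite{Ki} and Zhu \cite{Zh} and in the depth aspect by Fischer \cite{Fi}.
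Such expansions are not available on compact quotients.

Our results are unconditional, and they do not assume the Ramanujan conjecture.
On the other hand, we do not compute $\delta$, and we do not obtain a sharp $L^r$-bound for any fixed $r>2$.
We do not treat the split algebra.

\subsection{}
In \S\ref{sec: review} we fix notation and recall the spectral theory.
In \S\ref{sec: sieve} we count the exceptional representations.
In \S\ref{sec: slow} we introduce a class of non-negative functions that is stable under the non-linear operations of the proof.
The main results are proved in \S\ref{sec: main}, where Proposition \ref{prop: key} is the inductive step.

\section{Review of quaternionic automorphic forms} \label{sec: review}

\subsection{}
Fix a number field $F$ with ring of adeles $\A$.
All implied constants may depend on $F$.
Let $D$ be a quaternion algebra over $F$, and let $\dd$ be the product of its finite ramified primes.
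Let $\nn$ be a non-zero integral ideal.
Throughout the paper we assume that
\begin{equation} \label{eq: standing}
\dd\ne(1)\quad\text{and}\quad(\nn,\dd)=1.
\end{equation}
In particular $D$ is a division algebra.
Let $G$ be the quotient of $D^\times$ by its center, and let $\mu$ be the invariant probability measure on the compact space $[G]=G(F)\backslash G(\A)$.
Norms and inner products of functions refer to $\mu$, and $R$ denotes right translation.
Fix a maximal order $\mathcal O$ of $D$, and let $K\subset G(\A_{\fin})$ be the image of $\{x\in\widehat{\mathcal O}^\times:x\equiv1\bmod\nn\}$.

For $\p\nmid\dd\nn$ identify $G(F_\p)$ with $\PGL_2(F_\p)$ so that $K_\p$ is the standard maximal compact subgroup.
Put $a_\p=\operatorname{diag}(\varpi_\p,1)$, where $\varpi_\p$ is a uniformizer.
For $j=1,2$ and $K_\p$-invariant $f$ define
\[
T_\p^{(j)}f(x)=\Nm\p^{-j/2}\sum_{y\in K_\p a_\p^jK_\p/K_\p}f(xy).
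\]
These operators are self-adjoint, commute with one another and preserve non-negativity.
The operator $T^{(j)}_\p$ multiplies constants by $d_\p^{(j)}=\Nm\p^{j/2}(1+\Nm\p^{-1})$, which is also its norm on $L^1$ and $L^2$.
We have
\begin{equation} \label{eq: hecke}
(T_\p^{(1)})^2=T_\p^{(2)}+1+\Nm\p^{-1}.
\end{equation}

By a \emph{Hecke eigenfunction} we mean a function $\varphi\in L^2([G])$ that is $K_\p$-invariant and an eigenfunction of $T_\p^{(1)}$ for all $\p\nmid\dd\nn$.
No condition is imposed at the other places.
Its eigenvalues $\tau^{(j)}(\p)$ under $T^{(j)}_\p$ are real, and \eqref{eq: hecke} gives
\begin{equation} \label{eq: ampl}
\abs{\tau^{(1)}(\p)}+\abs{\tau^{(2)}(\p)}\ge1.
\end{equation}

\subsection{}
The space $L^2([G])$ is the orthogonal sum of the characters $\chi\circ\nrd$ with $\chi^2=1$ and of infinite-dimensional irreducible representations $\pi$, each occurring once.
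By \cite{JL}, we may identify these $\pi$ with distinct cuspidal representations of $\PGL_2(\A)$.
If $\pi$ is unramified at $\p\nmid\dd\nn$, then $T_\p^{(j)}$ acts on its $K_\p$-fixed vectors by
\[
\tau_\pi^{(1)}(\p)=\lambda_\pi(\p),\qquad\tau_\pi^{(2)}(\p)=\lambda_{\Ad\pi}(\p)-\Nm\p^{-1}.
\]
Here $\lambda$ denotes Dirichlet coefficients and $\Ad\pi$ is the adjoint lift to $\GL_3$ \cite{GJ}.
We have $\abs{\lambda_\pi(\p)}\le2\Nm\p^{1/4}$ by \cite{GJ}.

\begin{lemma} \label{lem: old}
Let $\p,\q\nmid\dd\nn$ be distinct primes of sufficiently large norm, let $j\in\{1,2\}$ and put $a=a_\p^ja_\q^j$.
Suppose that $\pi$ is unramified at $\p$ and $\q$.
Then every $v\in\pi$ fixed by $K\cap aKa^{-1}$ can be written as
\[
v=\sum_{0\le i,i'\le j}R(a_\p^ia_\q^{i'})\psi_{ii'},\qquad\psi_{ii'}\in\pi^K,\quad\norm{\psi_{ii'}}_2\le2\norm v_2.
\]
\end{lemma}

\begin{proof}
The expansion exists by the theory of oldforms \cite{Ca}.
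The inner product of the terms indexed by $(i,i')$ and $(k,k')$ is
$\omega_\p(\abs{i-k})\omega_\q(\abs{i'-k'})\sprod{\psi_{ii'}}{\psi_{kk'}}$.
Here $\omega_\p(0)=1$ and $\omega_\p(m)=\tau^{(m)}_\pi(\p)/d_\p^{(m)}\ll\Nm\p^{-1/4}$ for $m=1,2$.
Hence $\norm v_2^2\ge\frac14\sum\norm{\psi_{ii'}}_2^2$ when $\Nm\p$ and $\Nm\q$ are large.
\end{proof}

\subsection{}
Let $G_\infty^0$ be the identity component of $G(F\otimes\mathbb{R})$.
As $D$ varies there are only finitely many possibilities for this group, and we fix a left-invariant Riemannian metric on each.
Write $\abs h=\abs{h^{-1}}$ for the distance from $h$ to the identity, and let $B_r=\{h:\abs h<r\}$.
For an orthonormal basis $(Y_i)$ of the Lie algebra put
\[
\mathcal D(v)=\sum_i\norm{R(Y_i)v}_2^2.
\]
This quadratic form is compatible with the spectral decomposition.
If $\pi$ contains a smooth unit vector $v$ with $\mathcal D(v)\le Z$, where $Z\ge2$, then the Casimir eigenvalues of $\pi$ at all archimedean places are $O(Z)$.
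In that case the archimedean part of its analytic conductor is $Z^{O(1)}$.

\section{A consequence of the large sieve} \label{sec: sieve}

\subsection{} \label{sec: conv}
We shall argue by contradiction along a sequence, using the following conventions.
A parameter $Q$ tends to infinity through a sequence, and $D$, $\nn$ and all other objects may depend on $Q$, subject to $\Nm(\dd\nn)\le Q$.
All assertions are for sufficiently large $Q$.
We write $Y\lesssim Z$ or $Z\gtrsim Y$ if $Y\le Q^{o(1)}Z$.
When such an estimate involves a variable prime, representation or function, it is uniform in that variable.

Fix $0<\epsilon\le1/40$, independent of $Q$, and put $X=Q^\epsilon$.
Let
\[
\PP=\{\p\nmid\dd\nn:X<\Nm\p\le2X\},\qquad\RR=\{\rr\nmid\dd\nn:2X<\Nm\rr\le4X\}.
\]
Both sets have $\asymp X/\log X$ elements.
We write $\Av_\p$, $\Av_\rr$ and $\Av_{\p,\q}$ for the averages over $\PP$, over $\RR$, and over pairs of \emph{distinct} primes in $\PP$.
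Set
\[
\Theta^{(j)}=\Av_\p T_\p^{(j)},\qquad j=1,2.
\]

\subsection{}
We use the following large sieve inequality.
It is \cite[Theorem 1.1]{TZ}, combined with the polynomial bound \cite[Theorem A.1]{BTZ} for the number of cuspidal representations of bounded conductor.

\begin{theorem}[Thorner--Zaman] \label{thm: TZ}
For each $m$ there exists $c_m>0$ such that for all $C,M\ge1$, all $\epsilon'>0$ and all complex numbers $\alpha(\mathfrak m)$ we have
\[
\sum_\pi\Big|\sum_{\substack{\Nm\mathfrak m\le M\\(\mathfrak m,\mathfrak c_\pi)=1}}\lambda_\pi(\mathfrak m)\alpha(\mathfrak m)\Big|^2
\ll_{m,\epsilon'}(CM)^{\epsilon'}(M+C^{c_m})\sum_{\Nm\mathfrak m\le M}\abs{\alpha(\mathfrak m)}^2.
\]
Here $\pi$ runs over the cuspidal representations of $\PGL_m(\A)$ of analytic conductor at most $C$, and $\mathfrak c_\pi$ is the conductor ideal.
\end{theorem}

\begin{lemma} \label{lem: sieve}
Fix $m$ and $c>0$, and let $\SSS$ be $\PP$ or $\RR$.
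Let $\mathfrak G$ be the set of cuspidal representations of $\PGL_m(\A)$ that are unramified at $\SSS$ and have analytic conductor at most $Q^c$.
\begin{enumerate}
\item We have $\sum_{\p\in\SSS}\abs{\lambda_\pi(\p)}^2\lesssim\#\SSS$ for all $\pi\in\mathfrak G$.
\item If $b\gtrsim1$, then the number of $\pi\in\mathfrak G$ with $\abs{\sum_{\p\in\SSS}\lambda_\pi(\p)}\ge b\,\#\SSS$ is $\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an integer $\ell\ge cc_m/\epsilon$, and let $e_\ell$ be the $\ell$-th elementary symmetric polynomial in variables indexed by $\SSS$.
Apply Theorem \ref{thm: TZ} with $M=(4X)^\ell$ and with $\alpha$ supported on the products of $\ell$ distinct primes of $\SSS$.
The choices $\alpha=\overline{\lambda_\pi}$ and $\alpha=1$ give, respectively,
\begin{equation} \label{eq: el}
e_\ell(\abs{\lambda_\pi}^2)\lesssim X^\ell,\qquad\sum_{\pi\in\mathfrak G}\abs{e_\ell(\lambda_\pi)}^2\lesssim X^{2\ell}.
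\end{equation}

Put $\Sigma_2=\sum\abs{\lambda_\pi(\p)}^2$.
Each summand is $O(X)$, by the bound $\abs{\lambda_\pi(\p)}\le m\Nm\p^{1/2}$.
Choosing the $\ell$ primes one at a time, we see that either $\Sigma_2\ll X$ or $\ell!\,e_\ell(\abs{\lambda_\pi}^2)\ge(\Sigma_2/2)^\ell$.
This proves the first part.

Put $\Sigma_1=\sum\lambda_\pi(\p)$.
For $k\ge2$ the $k$-th power sum of the $\lambda_\pi(\p)$ is at most $\Sigma_2^{k/2}$ in absolute value.
By Newton's identities,
\[
\ell!\,e_\ell(\lambda_\pi)=\Sigma_1^\ell+O\Big(\sum_{k=2}^\ell\abs{\Sigma_1}^{\ell-k}\Sigma_2^{k/2}\Big).
\]
If $\abs{\Sigma_1}\ge b\,\#\SSS$, then the first term dominates and $\abs{e_\ell(\lambda_\pi)}\gtrsim X^\ell$.
The second part now follows from \eqref{eq: el}.
\end{proof}

\subsection{}
Let $\Fam$ be the set of infinite-dimensional $\pi\subset L^2([G])$ with the following two properties.
\begin{itemize}
\item $\pi$ contains a smooth unit vector $v$ with $\mathcal D(v)\le Q^6$.
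\item $\pi$ has a non-zero vector fixed by $K\cap aKa^{-1}$, where $a=a_\p^2a_\q^2$ for some distinct $\p,\q\in\PP$.
\end{itemize}
Each $\pi\in\Fam$ has analytic conductor $Q^{O(1)}$.
It is unramified at $\RR$, and it is ramified at no more than two primes of $\PP$.
Let $\Fam_0$ consist of the $\pi\in\Fam$ with $\pi^K\ne0$.

\begin{corollary} \label{cor: sieve}
Let $(\mathfrak G,\SSS,j)$ be one of $(\Fam_0,\PP,1)$, $(\Fam_0,\PP,2)$ and $(\Fam,\RR,1)$.
Then the mean of $\abs{\tau_\pi^{(j)}}^2$ over $\SSS$ is $\lesssim1$ for all $\pi\in\mathfrak G$.
If $b\gtrsim1$, then the mean of $\tau_\pi^{(j)}$ over $\SSS$ has absolute value at least $b$ for only $\lesssim1$ representations $\pi\in\mathfrak G$.
\end{corollary}

\begin{proof}
For $j=1$ this is Lemma \ref{lem: sieve}.
Let $j=2$ and $\pi\in\Fam_0$.
By \eqref{eq: standing}, the transfer of $\pi$ to $\PGL_2$ has a twisted Steinberg component, so it is not dihedral.
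Thus $\Ad\pi$ is cuspidal \cite{GJ}, and its analytic conductor is $Q^{O(1)}$ (cf.\ \cite{BH}).
By \cite[Theorem 4.1.2]{Ra}, $\Ad\pi$ determines $\pi$ up to a twist by a character.
Within $\Fam_0$ this character has order at most two and is unramified at the finite primes not dividing $\dd\nn$.
There are $\lesssim1$ such characters.
It remains to apply Lemma \ref{lem: sieve} with $m=3$.
\end{proof}

\section{Slowly varying functions} \label{sec: slow}

We keep the conventions of \S\ref{sec: conv}.

\subsection{}
\begin{definition}
A function $f:[G]\to[0,\infty)$ is \emph{slowly varying} if it is right-invariant under an open subgroup of $G(\A_{\fin})$ and
\[
f(xh)\le e^{2Q^2\abs h}f(x),\qquad x\in[G],\ h\in G_\infty^0.
\]
\end{definition}

This class is closed under non-negative linear combinations, minima, square roots, geometric means and right translation by $G(\A_{\fin})$.
In particular, it is preserved by the Hecke operators.

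Let $k$ be the probability density on $G_\infty^0$ proportional to $e^{-Q^2\abs h}$, and put
\[
\sm f(x)=\int_{G^0_\infty} f(xh)k(h)\,dh.
\]
Since balls in $G^0_\infty$ grow at most exponentially, $k$ gives mass $\gg1$ to $B_{Q^{-2}}$ and mass $O(e^{-Q/2})$ to the complement of $B_{1/Q}$.
The operator $\sm$ is a self-adjoint contraction of $L^2([G])$ that commutes with $G(\A_{\fin})$.
We have
\begin{equation} \label{eq: fAf}
f\ll\sm f\quad\text{if $f$ is slowly varying.}
\end{equation}
If $f\ge0$ is integrable and $K$-invariant, then $\sm f(xh)\le e^{Q^2\abs h}\sm f(x)$ by the triangle inequality.

For $\varphi\in L^2([G])$ define its \emph{envelope} by
\[
S\varphi(x)=\Big(\int_K\int_{G_\infty^0}\abs{\varphi(xuh)}^2k(h)\,dh\,du\Big)^{1/2},
\]
where $K$ has volume one.
Then $S\varphi$ is $K$-invariant, $\norm{S\varphi}_2=\norm\varphi_2$, and both $S\varphi$ and $(S\varphi)^4$ are slowly varying.
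If $\varphi$ is $K_\p$-invariant for all $\p\in\PP$, then Minkowski's inequality gives
\begin{equation} \label{eq: mink}
S(T^{(j)}_\p\varphi)\le T_\p^{(j)}(S\varphi),\qquad S(\Theta^{(j)}\varphi)\le\Theta^{(j)}(S\varphi).
\end{equation}

\subsection{}
\begin{lemma} \label{lem: sup}
There are constants $r_0,c_F>0$, depending only on $F$, such that for all $x\in[G]$ the map $y\mapsto xy$ is injective on $B_{r_0}K$ and
$\mu(xB_{Q^{-2}}K)\gg Q^{-2c_F}$.
Consequently, $\norm f_\infty\ll Q^{c_F}\norm f_2$ for every $K$-invariant slowly varying $f$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\in G(F)$ is conjugate in $G(\A)$ to an element of $B_{2r_0}K$.
Then $\trd(\gamma)^2/\nrd(\gamma)$ is an integer of $F$, and it is close to $4$ at all archimedean places if $r_0$ is small.
Hence it equals $4$.
Since $D$ has no non-zero nilpotent elements, $\gamma=1$.
This proves the injectivity.

Normalize the Haar measure of $G(\A_{\fin})$ so that the image of $\widehat{\mathcal O}^\times$ has volume one.
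Then $[G]$ has volume $O(\Nm\dd)$ by Eichler's mass formula (see \cite{Vo}), and $K$ has volume at least $\Nm\nn^{-4}$.
So we may take $c_F=3[F:\mathbb{Q}]+2$.
Finally, a $K$-invariant slowly varying $f$ is at least $e^{-2}f(x)$ on $xB_{Q^{-2}}K$.
\end{proof}

\begin{lemma} \label{lem: spectral}
Let $f$ be slowly varying and invariant under $K\cap aKa^{-1}$, where $a=a_\p^ja_\q^j$ with distinct $\p,\q\in\PP$ and $0\le j\le2$.
There is an orthogonal spectral decomposition
\[
f=f_{\mathrm{char}}+\sum_{\pi\in\Fam}f_\pi+f_{\mathrm{high}},\qquad
\norm{f_{\mathrm{char}}}_2\lesssim\norm f_1,\quad\norm{f_{\mathrm{high}}}_2\ll Q^{-1}\norm f_2.
\]
If $f$ is $K$-invariant, then only $\pi\in\Fam_0$ contribute.
\end{lemma}

\begin{proof}
Let $f_{\mathrm{char}}$ be the projection to the span of the characters and $f_\pi$ the projection to $\pi$.
The characters that contribute are unramified at the finite primes not dividing $\nn$, so there are $\lesssim1$ of them.
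This gives the first bound.
The function $f$ is locally Lipschitz along $G_\infty^0$, with $\mathcal D(f)\ll Q^4\norm f_2^2$.
On all remaining constituents that contribute we have $\mathcal D(v)\ge Q^6\norm v_2^2$.
This gives the second bound.
\end{proof}

Use Corollary \ref{cor: sieve} for the $f_\pi$ and the trivial operator norms for the other two terms.
For $K$-invariant slowly varying $f$ and $j=1,2$ we obtain
\begin{equation} \label{eq: mean}
\Av_\p\norm{T^{(j)}_\p f}_2^2+\Av_{\p,\q}\norm{T^{(j)}_\p T^{(j)}_\q f}_2^2+\Av_\rr\norm{T_\rr^{(1)}f}_2^2
\lesssim\norm f_2^2+X^4\norm f_1^2.
\end{equation}
This estimate replaces the Ramanujan conjecture.

\section{Small sets and the mass of Hecke eigenfunctions} \label{sec: main}

\subsection{}
In this subsection we fix $j\in\{1,2\}$ and a parameter $t\ge X^{10}$.
We abbreviate
\[
\Theta=\Theta^{(j)},\qquad T_\p=T_\p^{(j)}\quad(\p\in\PP),\qquad T_\rr=T_\rr^{(1)}\quad(\rr\in\RR).
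\]
The first lemma produces a function whose images under half of the $T_\rr$ lie essentially below a single function of small norm.

\begin{lemma} \label{lem: major}
Let $g_0$ be $K$-invariant and slowly varying, with
\[
\norm{g_0}_2\le1,\qquad\norm{g_0}_1\le t^{-1},\qquad\norm{\Theta g_0}_2\gtrsim1.
\]
Then there is a $K$-invariant slowly varying $g\le g_0$ with $\norm{\Theta g}_2\gtrsim1$ that has the following property.
For every $\kappa\gtrsim1$ there are a subset $\RR'\subset\RR$ with $\#\RR'\ge\frac12\#\RR$ and a $K$-invariant slowly varying $U$ such that
\[
\norm U_2\lesssim1,\qquad\norm U_1\le X^2t^{-1},\qquad\norm{(T_\rr g-U)_+}_2\le\kappa\quad(\rr\in\RR').
\]
The bound for $\norm U_2$ may depend on the sequence $\kappa$.
\end{lemma}

\begin{proof}
Let $\beta=\min(\frac12,\norm{\Theta g_0}_2)$ and
\[
g=\min(g_0,\beta^{-4}\Theta^2g_0).
\]
The difference $g'=g_0-g$ satisfies $0\le g'\le g_0$, and $\Theta^2g_0\le\beta^4g_0$ wherever $g'\ne0$.
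By positivity,
\[
\norm{\Theta g'}_2^2=\sprod{g'}{\Theta^2g'}\le\sprod{g'}{\Theta^2g_0}\le\beta^4\sprod{g'}{g_0}\le\beta^4.
\]
Hence $\norm{\Theta g}_2\ge\beta-\beta^2\gtrsim1$.

Let $b\gtrsim1$ be a parameter.
Put $\theta_\pi=\Av_\p\tau^{(j)}_\pi(\p)$ and $\Exc=\{\pi\in\Fam_0:\abs{\theta_\pi}\ge b\}$.
By Corollary \ref{cor: sieve}, $\#\Exc\lesssim1$ and $\abs{\theta_\pi}\lesssim1$.
Write
\[
T_\rr\Theta^2g_0=\sum_{\pi\in\Exc}\lambda_\pi(\rr)\theta_\pi^2\,g_{0,\pi}+\rho_\rr.
\]
The operator $T_\rr\Theta^2$ has norm $O(X^{5/2})$.
Lemma \ref{lem: spectral} and Corollary \ref{cor: sieve} therefore give
\[
\Av_\rr\norm{\rho_\rr}_2^2\le\Lambda b^4+X^{-14},
\]
where $\Lambda\lesssim1$ is independent of $b$.
Also, $\Av_\rr\sum_{\pi\in\Exc}\abs{\lambda_\pi(\rr)}^2\lesssim1$.
Let $\RR'$ be the set of $\rr$ for which both $\norm{\rho_\rr}_2^2$ and $\sum_{\pi\in\Exc}\abs{\lambda_\pi(\rr)}^2$ are at most four times their means.
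It contains at least half of $\RR$.

Put $U_0=(\sum_{\pi\in\Exc}\abs{g_{0,\pi}}^2)^{1/2}$, so that $\norm{U_0}_2\le1$.
By the Cauchy--Schwarz inequality there is $\Lambda'\lesssim1$ such that
\[
T_\rr g\le\beta^{-4}T_\rr\Theta^2g_0\le\Lambda'U_0+\beta^{-4}\abs{\rho_\rr},\qquad\rr\in\RR'.
\]
By \eqref{eq: fAf}, it follows that $T_\rr g\le C\Lambda'\sm U_0+C\beta^{-4}\sm\abs{\rho_\rr}$ with a constant $C$.
Take
\[
U=\min\Big(C\Lambda'\sm U_0,\ \sum_{\rr\in\RR}T_\rr g\Big).
\]
The first entry of the minimum gives the bound for $\norm U_2$, and the second gives the bound for $\norm U_1$.
For $\rr\in\RR'$ we have
\[
\norm{(T_\rr g-U)_+}_2\le C\beta^{-4}\norm{\rho_\rr}_2\le2C\beta^{-4}(\Lambda b^4+X^{-14})^{1/2}.
\]
This is at most $\kappa$ for a suitable choice of $b\gtrsim1$.
\end{proof}

For a non-negative function $H$ we write $H_{\ge t}=H\one_{\{H\ge t\}}$.

\begin{proposition} \label{prop: key}
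Let $\varphi\in L^2([G])$ be a unit vector such that $\norm{\Theta((S\varphi)_{\ge t})}_2\gtrsim1$.
Then there is a Hecke eigenfunction $\psi$ of norm one such that
\[
\norm{(S\psi)_{\ge X^{1/3}t}}_2\gtrsim1.
\]
\end{proposition}

\begin{proof}
Put $H=S\varphi$ and $g_0=\min(H,H^4/t^3)$.
This function is $K$-invariant and slowly varying, and
\[
H_{\ge t}\le g_0\le H,\qquad g_0\le H^2t^{-1},\qquad\sqrt{g_0}\le H^2t^{-3/2}.
\]
Thus Lemma \ref{lem: major} applies.
The resulting function $g$ satisfies
\begin{equation} \label{eq: g}
\norm g_2\le1,\qquad\norm g_1\le t^{-1},\qquad\norm{\sqrt g}_1\le t^{-3/2},\qquad\norm{\Theta g}_2\gtrsim1.
\end{equation}

\emph{Step 1: the auxiliary level.}
For distinct $\p,\q\in\PP$ put $a=a_\p^ja_\q^j$ and $d=d_\p^{(j)}d_\q^{(j)}\asymp X^j$.
For non-negative $K$-invariant $f,f'\in L^2([G])$ define
\[
[f,f'](x)=\sqrt{f(x)f'(xa)}.
\]
This function is invariant under $K\cap aKa^{-1}$.
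Averaging over $K$ gives
\begin{equation} \label{eq: bracket}
\norm{[f,f']}_2^2=d^{-1}\sprod f{T_\p T_\q f'}.
\end{equation}
Since $a$ commutes with $G(F_\rr)$, the Cauchy--Schwarz inequality gives
\begin{equation} \label{eq: CS}
T_\rr[f,f']\le[T_\rr f,T_\rr f'],\qquad\rr\in\RR.
\end{equation}
We shall study the slowly varying function $s=[g,g]$ for a suitable pair $(\p,\q)$.

Let $\sigma=\sprod g{T_\p T_\q g}\ge0$.
By \eqref{eq: mean} and \eqref{eq: g}, the diagonal terms in the expansion of $\norm{\Theta g}_2^2$ contribute $\lesssim X^{-1}$.
Hence $\Av_{\p,\q}\sigma\gtrsim1$.
On the other hand, \eqref{eq: mean} applied to $g$, $\sqrt g$ and $T_\rr g$ yields
\[
\Av_{\p,\q}\sigma^2\lesssim1,\qquad\Av_{\p,\q}\sprod{\sqrt g}{T_\p T_\q\sqrt g}\lesssim t^{-1},\qquad\Av_{\p,\q}\Av_\rr\norm{T_\p T_\q T_\rr g}_2\lesssim1.
\]
By the first of these bounds and the Cauchy--Schwarz inequality, $\sigma$ is at least half its mean on a set of pairs of density $\gtrsim1$.
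Apply Markov's inequality to the other two bounds and use \eqref{eq: bracket}.
We obtain a set $\Omega$ of pairs, of density $\gtrsim1$, on which
\begin{equation} \label{eq: s}
\norm s_2^2\gtrsim d^{-1},\qquad\norm s_1\lesssim(dt)^{-1},\qquad\Av_\rr\norm{T_\p T_\q T_\rr g}_2\lesssim1.
\end{equation}
In particular,
\begin{equation} \label{eq: gain}
\norm s_1\lesssim X^{-1/2}t^{-1}\norm s_2.
\end{equation}
The factor $X^{-1/2}$ is the source of the gain.

\emph{Step 2: a lower bound for $\Av_\rr T_\rr s$.}
By \eqref{eq: s} we can choose $\kappa\gtrsim1$ such that
\begin{equation} \label{eq: kappa}
8\kappa d^{-1}\Av_\rr\norm{T_\p T_\q T_\rr g}_2\le\tfrac14\norm s_2^2\qquad\text{for all }(\p,\q)\in\Omega.
\end{equation}
Let $U$ and $\RR'$ be given by Lemma \ref{lem: major} for this $\kappa$.
They do not depend on the pair.
Put $W=[U,U]$.
By \eqref{eq: mean}, $\Av_{\p,\q}\sprod U{T_\p T_\q U}\lesssim1$.
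After discarding at most half of $\Omega$ we may therefore assume that
\begin{equation} \label{eq: W}
\norm W_2\lesssim d^{-1/2}\lesssim\norm s_2\qquad\text{for all }(\p,\q)\in\Omega.
\end{equation}

For $\rr\in\RR'$ put $f_\rr=T_\rr g$ and $e_\rr=(f_\rr-U)_+$, so that $f_\rr=\min(f_\rr,U)+e_\rr$.
By \eqref{eq: CS} and the subadditivity of the square root,
\[
0\le T_\rr s\le[f_\rr,f_\rr]\le W+\xi_\rr,\qquad\xi_\rr=[e_\rr,f_\rr]+[f_\rr,e_\rr].
\]
By \eqref{eq: bracket} we have $\norm{\xi_\rr}_2^2\le4\kappa d^{-1}\norm{T_\p T_\q f_\rr}_2$.
So \eqref{eq: kappa} shows that the mean of $\norm{\xi_\rr}_2^2$ over $\RR'$ is at most $\frac14\norm s_2^2$.
Since $s\ge0$, relation \eqref{eq: hecke} implies $\norm{T_\rr s}_2\ge\norm s_2$.
Therefore
\[
\sprod{T_\rr s}W\ge\norm{T_\rr s}_2^2-\norm{T_\rr s}_2\norm{\xi_\rr}_2\ge\tfrac12\big(\norm s_2^2-\norm{\xi_\rr}_2^2\big),\qquad\rr\in\RR'.
\]
The left-hand side is non-negative for all $\rr\in\RR$.
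Hence $\sprod{\Av_\rr T_\rr s}W\ge\frac3{16}\norm s_2^2$.
By \eqref{eq: W} there is $\gamma\gtrsim1$, independent of the pair, such that
\begin{equation} \label{eq: gamma}
\norm{\Av_\rr T_\rr s}_2\ge\gamma\norm s_2\qquad\text{for all }(\p,\q)\in\Omega.
\end{equation}

\emph{Step 3: return to the original level.}
Put $\theta'_\pi=\Av_\rr\lambda_\pi(\rr)$ and
\[
\Exc'=\{\pi\in\Fam:\abs{\theta_\pi'}\ge\gamma/2\}.
\]
This set does not depend on the pair, and $\#\Exc'\lesssim1$ by Corollary \ref{cor: sieve}.
At most $2\#\Exc'$ primes of $\PP$ ramify in a member of $\Exc'$.
The pairs containing such a prime have density $\lesssim X^{-1}$, whereas $\Omega$ has density $\gtrsim1$.
Thus we can fix $(\p,\q)\in\Omega$ such that every $\pi\in\Exc'$ is unramified at $\p$ and $\q$.

Decompose $s$ as in Lemma \ref{lem: spectral}.
By \eqref{eq: gain}, the terms $s_{\mathrm{char}}$ and $s_{\mathrm{high}}$ contribute $O(X^{-1}\norm s_2^2)$ to $\norm{\Av_\rr T_\rr s}_2^2$.
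The representations in $\Fam\setminus\Exc'$ contribute at most $\frac14\gamma^2\norm s_2^2$.
By \eqref{eq: gamma},
\[
\sum_{\pi\in\Exc'}\abs{\theta'_\pi}^2\norm{s_\pi}_2^2\ge\tfrac12\gamma^2\norm s_2^2.
\]
As $\abs{\theta'_\pi}\lesssim1$, some $\pi\in\Exc'$ satisfies $\norm{s_\pi}_2\gtrsim\norm s_2$.
Apply Lemma \ref{lem: old} to $v=s_\pi$ and use $\sprod s{s_\pi}=\norm{s_\pi}_2^2$.
We find a unit vector $\psi\in\pi^K$ and an element $a'\in G(\A_{\fin})$ with
$\abs{\sprod s{R(a')\psi}}\gtrsim\norm s_2$.
The vector $\psi$ is a Hecke eigenfunction.

Finally, $\sm\abs\psi\le S\psi$ by the Cauchy--Schwarz inequality.
Together with \eqref{eq: fAf} this gives
\[
\norm s_2\lesssim\sprod s{R(a')\abs\psi}\ll\sprod{\sm s}{R(a')\abs\psi}\le\sprod s{R(a')S\psi}
\le X^{1/3}t\norm s_1+\norm s_2\norm{(S\psi)_{\ge X^{1/3}t}}_2.
\]
By \eqref{eq: gain}, the first term on the right is $\lesssim X^{-1/6}\norm s_2$.
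The proposition follows.
\end{proof}

\subsection{}
We can now state the main results.
Call a measurable set $E\subset[G]$ \emph{$(Q,\eta)$-small} if
\[
\mu(EB_{1/Q}K)\le Q^{-\eta}.
\]

\begin{theorem} \label{thm: operator}
Let $0<\eta\le1$ and $0<\epsilon\le\eta/40$.
There exist $\delta,Q_0>0$, depending only on $F$, $\eta$ and $\epsilon$, with the following property.
Let $Q\ge Q_0$ and $X=Q^\epsilon$.
Suppose that $D$ and $\nn$ satisfy \eqref{eq: standing} and $\Nm(\dd\nn)\le Q$.
Then
\[
\norm{\Theta^{(j)}f}_2\le Q^{-\delta}\norm f_2,\qquad j=1,2,
\]
for every $f\in L^2([G])$ that is $K_\p$-invariant for all $\p\in\PP$ and vanishes outside a $(Q,\eta)$-small set.
\end{theorem}

\begin{proof}
If the theorem fails, then for some $j$ there is a sequence $Q\to\infty$, with unit vectors $f$ supported on $(Q,\eta)$-small sets $E$, such that $\norm{\Theta^{(j)}f}_2\gtrsim1$.
Let $H=Sf$ and $t=X^{10}\le Q^{\eta/4}$.
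By \eqref{eq: mink}, $\norm{\Theta^{(j)}H}_2\gtrsim1$.
The integral of $H^2$ outside $EB_{1/Q}K$ is at most the mass of $k$ outside $B_{1/Q}$.
Hence
\[
\norm{H-H_{\ge t}}_2^2\le t^2Q^{-\eta}+O(e^{-Q/2})\ll X^{-20}.
\]
Since $\Theta^{(j)}$ has norm $O(X)$, we get $\norm{\Theta^{(j)}(H_{\ge t})}_2\gtrsim1$.

Proposition \ref{prop: key} now gives a Hecke eigenfunction $\psi$ of norm one such that $H'=S\psi$ satisfies $\norm{H'_{\ge t'}}_2\gtrsim1$, where $t'=X^{1/3}t$.
By \eqref{eq: ampl} and \eqref{eq: mink} we have $H'\le\Theta^{(1)}H'+\Theta^{(2)}H'$.
Pairing with $H'_{\ge t'}$ and using self-adjointness, we obtain
\[
\norm{H'_{\ge t'}}_2^2\le\norm{\Theta^{(1)}(H'_{\ge t'})}_2+\norm{\Theta^{(2)}(H'_{\ge t'})}_2.
\]
After passing to a subsequence, the hypothesis of Proposition \ref{prop: key} therefore holds for $\psi$, $t'$ and some $j$.

Fix an integer $m>3c_F/\epsilon$ and repeat this step $m$ times.
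As $m$ is independent of $Q$, all losses remain $Q^{o(1)}$.
We arrive at a unit vector whose envelope exceeds $X^{10}Q^{c_F}$ somewhere.
This contradicts Lemma \ref{lem: sup}.
\end{proof}

\begin{theorem} \label{thm: mass}
Let $0<\eta\le1$.
There exist $\delta,Q_0>0$, depending only on $F$ and $\eta$, with the following property.
Let $Q\ge Q_0$, and suppose that $D$ and $\nn$ satisfy \eqref{eq: standing} and $\Nm(\dd\nn)\le Q$.
Then for every Hecke eigenfunction $\varphi$ and every $(Q,\eta)$-small set $E$ we have
\[
\int_E\abs\varphi^2\,d\mu\le Q^{-\delta}\norm\varphi_2^2.
\]
\end{theorem}

\begin{proof}
The set $EK$ is also $(Q,\eta)$-small.
Apply Theorem \ref{thm: operator} with $\epsilon=\eta/40$ to $f=\abs\varphi\one_{EK}$.
By \eqref{eq: ampl}, $\abs\varphi\le(\Theta^{(1)}+\Theta^{(2)})\abs\varphi$.
Thus
\[
\norm f_2^2=\sprod{\abs\varphi}f\le\sprod{\abs\varphi}{(\Theta^{(1)}+\Theta^{(2)})f}\le2Q^{-\delta}\norm\varphi_2\norm f_2.\qedhere
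\]
\end{proof}

The parameter $Q$ in Theorem \ref{thm: mass} measures the resolution of $E$, and it need not be related to the archimedean type of $\varphi$.
To apply the theorem to level sets of $\varphi$, we take $Q$ large enough to resolve them.

\begin{corollary} \label{cor: norms}
Suppose that \eqref{eq: standing} holds and $\Nm(\dd\nn)\le Q$.
Let $\varphi$ be a $K$-invariant Hecke eigenfunction of norm one such that $\abs{\varphi(xh)-\varphi(x)}\le Q\abs h$ for all $x\in[G]$ and $h\in G_\infty^0$.
Then for each fixed $0<r<2$ we have
\[
\norm\varphi_r\ge Q^{-o(1)}\qquad\text{and}\qquad\int_{[G]}\abs\varphi^2\log\abs\varphi^2\,d\mu=o(\log Q)
\]
as $Q\to\infty$, uniformly in $D$, $\nn$ and $\varphi$.
\end{corollary}

\begin{proof}
Fix $0<\eta\le1$ and let $E=\{\abs\varphi\ge Q^\eta\}$.
On $EB_{1/Q}K$ we have $\abs\varphi\ge Q^\eta-1$, so $E$ is $(Q,\eta)$-small for large $Q$.
Hence $\int_E\abs\varphi^2\le Q^{-\delta}$, and $\frac12\le Q^{\eta(2-r)}\norm\varphi_r^r$.
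The Lipschitz condition and Lemma \ref{lem: sup} give $\norm\varphi_\infty\le Q^{O(1)}$.
The integral in the statement is therefore at most $(2\eta+O(Q^{-\delta}))\log Q$.
It is non-negative by Jensen's inequality.
Now let $\eta\to0$.
\end{proof}

\begin{remark}
By Sobolev's inequality on the sets $xB_{r_0}K$ of Lemma \ref{lem: sup}, the Lipschitz condition holds with $Q$ polynomial in $\Nm(\dd\nn)$ and in a fixed Sobolev norm of $\varphi$.
For Maass forms, holomorphic forms and spherical harmonics, $Q$ is thus polynomial in the discriminant, the level, the weight and the eigenvalue.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm: intro}]
Take $F=\mathbb{Q}$, $\nn=(1)$ and $Q=N$, and let $D$ be ramified exactly at $N$ and $\infty$.
The Deuring correspondence (see \cite{Vo}) identifies $V$ with $[G]/G_\infty^0K$ and $M_p$ with $\sqrt p\,T_p^{(1)}$.
Under this identification $\mu(E)=12\abs E/(N-1)$.
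For large $N$ the preimage of $E$ in $[G]$ is therefore $(Q,\eta/2)$-small.
The first part follows from Theorem \ref{thm: mass}, since the weights lie between $\frac13$ and $1$.

For the second part we may assume that $E\ne\emptyset$.
Put $u_p=\sprod{T_p^{(2)}\one_E}{\one_E}/\mu(E)\ge0$.
By Theorem \ref{thm: operator}, the mean of $u_p$ over $\PP$ is at most $N^{-\delta}$.
So $u_p\le N^{-\delta/2}$ for all but a proportion $N^{-\delta/2}$ of the primes.
The function $M_p\one_E$ is supported on $\mathcal N_p(E)$ and has integral $(p+1)\mu(E)$.
By \eqref{eq: hecke},
\[
\norm{M_p\one_E}_2^2=(p+1+pu_p)\mu(E).
\]
The Cauchy--Schwarz inequality gives $\mu(\mathcal N_p(E))\ge(p+1)\mu(E)/(1+u_p)$.
The assertion follows on decreasing $\delta$.
\end{proof}

\end{document}
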